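\documentclass[a4paper]{article}
\usepackage[a4paper,total={5.7in,9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\germ}{\mathcal G}
\newcommand{\stat}{\mathcal S}
\newcommand{\Ind}{\mathcal I}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle_N}
\DeclareMathOperator{\sgn}{sgn}

\title{Hydrodynamic limit for asymmetric particle systems on networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

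\begin{document}
\maketitle

\begin{abstract}
We study attractive particle systems, such as the asymmetric exclusion process, on a finite network with long edges. At the vertices we allow any local, $L^1$ contractive dynamics. We prove that under Euler scaling the particle density converges to the unique entropy solution of a scalar conservation law on the network. The coupling condition at a vertex is generated by the stationary measures of the particle system. Although these are not known explicitly, we show that each extremal one has a limiting density along every edge, and that there are always enough of them to force uniqueness. As applications we derive Daganzo's merge rule from the totally asymmetric exclusion process, and we identify the limit of the open asymmetric exclusion process for arbitrary constant boundary rates.
\end{abstract}

\section{Introduction}

Driven lattice gases on networks are used to model road traffic and the transport of molecular motors in cells; see \cite{EPK,NKP,PK}. On a single line their large-scale behaviour is well understood. If space and time are both rescaled by a large factor $N$, the particle density converges to the entropy solution of a conservation law
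\begin{equation}\label{eq:cl}
u_t+f(u)_x=0,
\end{equation}
where $f(\rho)$ is the equilibrium current at density $\rho$ \cite{Rez,BGRS}. This paper determines what becomes of this \emph{hydrodynamic limit} when several lines meet.

Take a finite graph, replace its $k$-th edge by a chain of about $NL^k$ sites, and let particles pass between the chains according to a local rule at each vertex. On each edge one expects
\begin{equation}\label{eq:net}
u^k_t+f^k(u^k)_x=0,\qquad u^k(x,0)=\bar u^k(x),\qquad 0<x<L^k .
\end{equation}
These equations do not determine $u$, since many different coupling conditions can be imposed at the vertices. The problem is to show that the particles select one of them, and to say which.

\begin{example}\label{ex:merge}
In the totally asymmetric simple exclusion process (TASEP) each site holds at most one particle, which jumps forward at rate one if the next site is empty. The flux is $f(u)=u(1-u)$. Let $m\ge2$ such roads lead into a single one, the particles on the last site of each incoming road jumping at rate one to the first site of the outgoing road. The stationary measures of this process are in general unknown. We will nevertheless compute its hydrodynamic limit.
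\end{example}

The physics literature treats such junctions by mean-field closures, hydrodynamic heuristics and simulation \cite{PK,EPK,NKP,ZKR}. Correlations at a junction persist as $N\to\infty$, and they have been observed to change the mean-field predictions \cite{BHJ}. To our knowledge, no hydrodynamic limit has been proved for asymmetric exclusion at a vertex of degree three or more, not even in Example~\ref{ex:merge}.

For vertices of degree two, Sepp\"al\"ainen \cite{Sep} treated TASEP with a slow bond; see \cite{BGS} for recent work on TASEP with discontinuous rates. The closest result to ours is due to Bahadoran \cite{Bah04}. He showed that a local perturbation of a system on $\Z$ is described by one number, its maximal current $\phi$, provided that $\min(f,\phi)$ is first nondecreasing and then nonincreasing. For vertices of degree one, that is, open boundaries, Bahadoran \cite{Bah12} derived the boundary conditions of Bardos, le Roux and N\'ed\'elec (BLN) \cite{BLN} for reservoirs that imitate the bulk equilibrium. He also records the conjecture that a general boundary mechanism acts only through an effective density. Xu \cite{Xu21,Xu22} treated the exclusion process with accelerated stirring and with fast, slow or certain one-sided reservoirs, and conjectured the boundary densities for general rates of order one. Junction conditions have also been derived from deterministic traffic models; see for instance \cite{CFM,ACC}.

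Our main result, Theorem~\ref{thm:main}, establishes the hydrodynamic limit on every finite network. The vertices may have any degree, and the edges may carry different systems. The fluxes may have any shape as long as they have no affine pieces. The junctions may contain slow bonds, buffers and reservoirs, and the initial distribution is only required to have a macroscopic profile. (The hypotheses on the dynamics in \cite{Bah04} are of a different kind, so that result is not contained in ours.)

Our guiding idea comes from the work of Fjordholm, Musch and Risebro on finite volume schemes \cite{FMR}, which builds on the theory of germs \cite{AKR} and of adapted entropies \cite{AP}. They read off the vertex condition from the \emph{stationary states of the discrete dynamics}. Each such state yields an entropy inequality by monotonicity, and a large enough family of them yields uniqueness. For monotone fluxes they compute such a family. We replace the scheme by a Markov process and its stationary states by stationary measures. On the line, explicit product measures were used in this way for a zero-range process in \cite{CEK}. At a junction no formulas are available, and the two main steps of this paper take their place. We prove that every extremal stationary measure looks like a constant far out on each edge (Theorem~\ref{thm:far}), and that the resulting family of constants is always large enough (Proposition~\ref{prop:rich} and Lemma~\ref{lem:rich}). Inside the edges we combine the microscopic entropy inequalities of Rezakhanlou \cite{Rez} with compensated compactness, which Fritz and T\'oth \cite{FT} used for particle systems with added viscosity.

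Section~\ref{sec:ent} defines entropy solutions on networks, and Section~\ref{sec:uni} gives a criterion for their uniqueness. The particle systems are introduced in Section~\ref{sec:ps}. We prove compactness in Section~\ref{sec:comp}, analyse the stationary measures in Section~\ref{sec:stat}, and prove convergence in Section~\ref{sec:conv}. In Section~\ref{sec:ex} we solve Example~\ref{ex:merge}. We also prove there the effective density conjecture for contractive boundaries and bell-shaped fluxes, and Xu's formula for constant rates and unaccelerated dynamics.

\section{Entropy solutions on networks}\label{sec:ent}

A \emph{network} is a finite graph whose $k$-th edge is an interval $(0,L^k)$ with $0<L^k\le\infty$. Every finite endpoint is attached to a vertex. Loops, multiple edges and vertices of degree one are allowed. Each edge has a capacity $K^k\in\mathbb N$ and a Lipschitz flux $f^k\colon[0,K^k]\to\R$, and we assume that
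\begin{equation}\label{eq:nonlin}
f^k\text{ is not affine on any interval.}
\end{equation}
We drop the superscript when only one edge is involved.

Let $\Ind_v$ be the set of edge ends, or \emph{branches}, at the vertex $v$, and put $B_v=\prod_{k\in\Ind_v}[0,K^k]$. \emph{Whenever we work at a fixed vertex, $x$ denotes the distance from it.} Thus all branches point outwards, and $f^k$ changes sign if this reverses the orientation of the edge.

\subsection{Solutions on an edge}
Define the entropy fluxes
\[
q_+(a,b)=f(\max(a,b))-f(b),\qquad q(a,b)=q_+(a,b)+q_+(b,a).
\]
Then $q(a,b)=\sgn(a-b)(f(a)-f(b))$ and
\begin{equation}\label{eq:qid}
q(a,b)=2q_+(a,b)-f(a)+f(b).
\end{equation}
A measurable function $u$ on an open rectangle, with values in $[0,K]$, is a \emph{Kruzhkov solution} if, for all $\kappa\in[0,K]$,
\[
\partial_t(u-\kappa)^++\partial_xq_+(u,\kappa)\le0,\qquad
\partial_t(\kappa-u)^++\partial_xq_+(\kappa,u)\le0
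\]
in the sense of distributions. Taking $\kappa=0$ and $\kappa=K$ shows that $u$ solves \eqref{eq:cl}. We always use the representative that is weakly continuous in $t$.

\begin{lemma}[Traces]\label{lem:trace}
A number $a\in[0,K]$ is determined by the values $q_+(a,\kappa)$ for rational $\kappa$. Every Kruzhkov solution has a strong trace, that is, an essential limit in $L^1_\loc$, on each side of its rectangle.
\end{lemma}
\begin{proof}
If $a<b$ give the same values, then $f(\kappa)=f(b)$ on $(a,b)$, contrary to \eqref{eq:nonlin}. By Panov's theorem \cite{Pan}, which only requires a continuous flux, the normal component of $(|u-\kappa|,q(u,\kappa))$ has a strong trace for every $\kappa$. On a side $t=\text{const}$ we take $\kappa=0$. On a side $x=\text{const}$ we obtain traces of $f(u)=f(0)+q(u,0)$ and, by \eqref{eq:qid}, of every $q_+(u,\kappa)$. The map $a\mapsto(q_+(a,\kappa))_\kappa$ is a continuous injection of a compact set, so its inverse is continuous. Hence $u$ has a trace.
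\end{proof}

\subsection{Entropy conditions}
\begin{definition}
The \emph{dual} of a set $\stat\subset B_v$ is
\[
\stat^*=\Bigl\{r\in B_v:\ \sum_{k\in\Ind_v}q^k(r^k,c^k)\le0\ \text{ for all }c\in\stat\Bigr\}.
\]
A set $\germ\subset B_v$ is \emph{mutually consistent} if $\germ\subset\germ^*$.
\end{definition}

We do not impose a Rankine--Hugoniot condition, because our vertices may create and absorb particles.

\begin{definition}[Entropy solution]\label{def:sol}
Let a set $\germ_v\subset B_v$ be given for each vertex. A family $u=(u^k)$ is an \emph{entropy solution} of \eqref{eq:net} with respect to $(\germ_v)$ if each $u^k$ is a Kruzhkov solution on $(0,L^k)\times(0,\infty)$ with initial trace $\bar u^k$, and if the vector of traces at each vertex $v$ lies in $\germ_v$ for a.e.\ $t$.
\end{definition}

The next definition says when a family of stationary states is large enough.

\begin{definition}[Rich set]
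A set $\stat\subset B_v$ is \emph{rich} if for every $r\in B_v$ there is a probability measure $\pi$ on the closure of $\stat$ such that, for all $k\in\Ind_v$,
\begin{equation}\label{eq:rich}
\int q^k_+(c^k,\kappa)\,\pi(dc)\ge0\ \text{ for }\kappa\ge r^k,\qquad
\int q^k_+(\kappa,c^k)\,\pi(dc)\ge0\ \text{ for }\kappa\le r^k .
\end{equation}
\end{definition}

For $\pi=\delta_c$, this says that $c^k$ can be joined to $r^k$ by waves of nonnegative speed. Richness is thus an averaged form of the completeness of \cite{AKR}, in the spirit of the measure-valued boundary conditions of \cite{Sze}.

\section{Stability and Uniqueness}\label{sec:uni}

The following theorem is proved as in \cite{AKR,FMR}. Let $\chi^k=1$ on finite edges and $\chi^k=e^{-x}$ on infinite ones, and put $\|u\|=\sum_k\int|u^k|\chi^k\,dx$.

\begin{theorem}[Stability]\label{thm:uni}
If every $\germ_v$ is mutually consistent, then any two entropy solutions satisfy $\|u(t)-\tilde u(t)\|\le e^{Ct}\|u(0)-\tilde u(0)\|$ for a.e.\ $t$, where $C$ is the largest Lipschitz constant of the fluxes.
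\end{theorem}
\begin{proof}
Doubling of variables \cite{Kru} gives $\partial_t|u^k-\tilde u^k|+\partial_xq^k(u^k,\tilde u^k)\le0$ inside each edge. Test with $\chi^k$ times a cutoff near the vertices, and remove the cutoff using Lemma~\ref{lem:trace}. In the sense of distributions,
\[
\frac{d}{dt}\|u-\tilde u\|\le C\|u-\tilde u\|+\sum_v\sum_{k\in\Ind_v}q^k\bigl(u^k(0,t),\tilde u^k(0,t)\bigr).
\]
The double sum is nonpositive. Since the initial data are attained strongly, Gronwall's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{lem:rich}
If $\stat$ is rich, then $\stat^*$ is mutually consistent.
\end{lemma}
\begin{proof}
Let $r,\tilde r\in\stat^*$, and let $\pi$ satisfy \eqref{eq:rich} for $r$. Since $r\in\stat^*$,
\[
\sum_k\Bigl(\int q_+^k(c^k,r^k)\,\pi(dc)+\int q_+^k(r^k,c^k)\,\pi(dc)\Bigr)\le0 .
\]
Each integral is nonnegative by \eqref{eq:rich}, so all of them vanish. Subtracting the two integrals with index $k$ gives $\int f^k(c^k)\,\pi(dc)=f^k(r^k)$. For $\kappa\ge r^k$, \eqref{eq:qid} and \eqref{eq:rich} now yield
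\[
\int q^k(c^k,\kappa)\,\pi(dc)\ge f^k(\kappa)-f^k(r^k)=q^k(r^k,\kappa).
\]
For $\kappa\le r^k$ we use \eqref{eq:qid} with $(a,b)=(\kappa,c^k)$ and get the lower bound $f^k(r^k)-f^k(\kappa)$, which is again $q^k(r^k,\kappa)$. Therefore
\[
\sum_kq^k(r^k,\tilde r^k)\le\int\sum_kq^k(c^k,\tilde r^k)\,\pi(dc)\le0 .\qedhere
\]
\end{proof}

\section{Particle systems}\label{sec:ps}

\subsection{Lattice gases on networks}
A \emph{configuration} $\eta$ assigns to each site $y$ an integer $\eta_y$ between $0$ and the finite capacity of that site.

\begin{definition}[Move]
A \emph{move} with finite support $\Lambda$ is a map $T$ on configurations which reads and changes only the sites in $\Lambda$, and which satisfies
\begin{equation}\label{eq:move}
\sum_{y\in\Lambda}\bigl((T\eta)_y-(T\xi)_y\bigr)^+\le\sum_{y\in\Lambda}(\eta_y-\xi_y)^+\qquad\text{for all }\eta,\xi .
\end{equation}
It is \emph{conservative} if it preserves the number of particles in $\Lambda$.
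\end{definition}

Moves preserve order. Conversely, every local, conservative, order preserving map is a move, by the Crandall--Tartar lemma \cite{CT}. An example is the jump of one particle from $y$ to $y'$, suppressed if $y$ is empty or $y'$ is full. Adding a particle at $y$ unless $y$ is full, and removing one unless $y$ is empty, are moves as well.

A particle system is specified by a family of moves $T$ with rates $\lambda_T$. Each move is applied whenever its own Poisson clock rings. For the families below this defines a Feller process on a compact space, and the local functions form a core for its generator \cite[Chapter I]{Lig}. Two processes are \emph{coupled} if they use the same clocks for the moves they have in common. Initial configurations are always independent of the clocks.

A \emph{gas} is a system on $\Z$ with capacity $K$, given by finitely many conservative moves with support $\{0,\dots,R\}$ and all their translates. We assume that our gases have the following properties.
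\begin{itemize}
\item[(A1)] The translation invariant stationary measures are the mixtures of a stochastically increasing family $(\nu_\rho)_{0\le\rho\le K}$, where $\nu_\rho$ is ergodic under translations and has density $\rho$.
\item[(A2)] Every translation invariant stationary measure for two coupled copies is concentrated on $\{\eta\le\xi\}\cup\{\xi\le\eta\}$.
\item[(A3)] The mean current $f(\rho)$ across a bond under $\nu_\rho$ satisfies \eqref{eq:nonlin}.
\end{itemize}
In an ordered coupling of $\nu_\rho$ and $\nu_{\rho'}$ we have $\E|\eta_i-\eta'_i|=|\rho-\rho'|$, so $f$ is Lipschitz. Clearly $f(0)=f(K)=0$.

\begin{example}\label{ex:gas}
Consider the exclusion process with a finite range jump kernel $p$ whose support generates $\Z$. It satisfies (A1) and (A2) with Bernoulli measures $\nu_\rho$ \cite[Section VIII.3]{Lig}. Its flux is $\rho(1-\rho)\sum_zzp(z)$, so (A3) holds whenever the drift is nonzero. The same is true of the irreducible attractive misanthrope processes with bounded occupation, finite range and product stationary measures \cite{Coc,Rez}. For nonzero drift their flux is analytic and nonzero on $(0,K)$ and vanishes at both ends, which gives (A3).
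\end{example}

\begin{definition}[Particle system on a network]
Choose a gas for each edge. At scale $N$, edge $k$ consists of the sites $1\le i\le NL^k$ and carries all moves of its gas that are supported on these sites. Each vertex has a finite, possibly empty, set of sites of its own, and finitely many \emph{junction moves}. These are supported on the sites of the vertex and the first few sites of its branches. They and their rates do not depend on $N$, and they need not be conservative.

The \emph{star} of $v$ is the system with the single vertex $v$, in which all branches of $v$ are infinitely long.
\end{definition}

A process \emph{obeys the gas} at site $i$ if the moves whose support contains $i$ are exactly those of the gas. We fix $i_0$ such that this holds at all sites at distance at least $i_0$ from the vertices. From now on $C$ denotes constants that depend only on the model and on the test functions.

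\subsection{Microscopic entropy inequalities}
Let $\eta,\xi$ be coupled, and put $e_y=(\eta_y-\xi_y)^+$. Let $T$ be a move of the gas with support $\{z,\dots,z+R\}$, and let $\Delta e$ be the change in $e$ that it causes. Define
\[
a^T_i=\sum_{i<y\le z+R}\Delta e_y\quad\text{for }z\le i<z+R,\qquad a_i^T=0\quad\text{otherwise}.
\]
Then $\Delta e_i\le a^T_{i-1}-a^T_i$ for all $i$. For $i=z$ this is \eqref{eq:move}, and for all other $i$ it is an equality. The microscopic entropy flux across the bond $(i,i+1)$ is the bounded local function
\[
h_i(\eta,\xi)=\sum_T\lambda_Ta_i^T(\eta,\xi).
\]
The particle current is $j_i(\eta)=h_i(\eta,0)$, so that $f(\rho)=\nu_\rho(j_0)$. From the definition,
\begin{equation}\label{eq:hprop}
\begin{gathered}
h_i(\eta,\xi)-h_i(\xi,\eta)=j_i(\eta)-j_i(\xi),\\
h_i(\eta,\xi)=0\quad\text{if }\eta\le\xi\text{ on }[i-R,i+R].
\end{gathered}
\end{equation}

Let $A_i(t)$ be the sum of the $a_i^T$ over the moves performed up to time $t$. Then $dA_i=h_i\,dt+dM_i$, where $M_i$ is a martingale. At each site where both processes obey the gas,
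\begin{equation}\label{eq:micro}
d\Gamma_i:=dA_{i-1}-dA_i-de_i\ge0 .
\end{equation}
There is also a version that includes the vertices. Let $\theta\ge0$ be a finitely supported function of the sites, constant within distance $i_0$ of each vertex. Suppose that the two processes share all moves that meet the support of $\theta$. Summing by parts for the moves of the gases, and using \eqref{eq:move} for the junction moves, we get
\begin{equation}\label{eq:weighted}
d\sum_y\theta_ye_y\le\sum_k\sum_i(\theta^k_{i+1}-\theta^k_i)\,dA^k_i .
\end{equation}

It is convenient to absorb the martingales in \eqref{eq:micro}. Let $Y_i$ solve $dY_i=-Y_i\,dt+dM_i$, starting from zero. Then
\begin{equation}\label{eq:micro2}
d\Gamma_i=(\tilde h_{i-1}-\tilde h_i)\,dt-d\tilde e_i,\qquad
\tilde e_i=e_i+Y_i-Y_{i-1},\quad\tilde h_i=h_i+Y_i .
\end{equation}
The martingales have bounded jumps and jump rates, and $M_i$, $M_{i'}$ never jump together if $|i-i'|>R$. Hence
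\begin{equation}\label{eq:cov}
\bigl|\E\,Y_i(t)Y_{i'}(t')\bigr|\le C\exp(-|t-t'|)\,\ind_{\{|i-i'|\le R\}} .
\end{equation}

\section{Compactness on the edges}\label{sec:comp}

Let $0<a\le\infty$, and let $O$ be $(0,a)\times(0,\infty)$ or $(0,a)\times\R$. A sequence of processes $\eta^N$ is \emph{admissible in $O$} if $\eta^N$ obeys the gas for $i_0\le i\le aN-i_0$ and starts at time $0$ or $-N^2$, respectively. The initial distributions are arbitrary, and all processes are realized on one probability space. For a block size $\ell=\ell_N$ and a field $g_i(t)$ we write
\[
\av{g}(x,t)=\frac1{2\ell+1}\sum_{|i-\lceil Nx\rceil|\le\ell}g_i(Nt),
\]
where undefined terms are set to zero. Numbering a finite edge from its other end changes $\av\eta$, up to reflection, by $O(1/\ell)$. This will not affect any limit.

We first prove a uniform version of the one-block estimate of \cite{Rez}.

\begin{lemma}[One-block estimate]\label{lem:block}
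There is a sequence $\ell_N\to\infty$ with $\ell_N\le N^{1/4}$, depending only on the gases of the network, with the following property. If $\eta^N,\xi^N$ are coupled and admissible in $O$, and $U^N=\av{\eta^N}$, $W^N=\av{\xi^N}$, then for every compact $O'\subset O$,
\[
\E\iint_{O'}\bigl|\av e-(U^N-W^N)^+\bigr|+\bigl|\av h-q_+(U^N,W^N)\bigr|\,dx\,dt\to0 .
\]
\end{lemma}
\begin{proof}
Fix $\ell$, let a hat denote the average over $|i|\le\ell$, and put
\[
V_\ell=|\hat e-(\hat\eta-\hat\xi)^+|+|\hat h-q_+(\hat\eta,\hat\xi)| .
\]
Consider a coupled pair that obeys the gas on $[-n,2n]$. Average its law over the times in $[0,n]$ and over the shifts by $1,\dots,n$. Let $\delta(\ell,n)$ be the supremum, over all such pairs, of the mean of $V_\ell$ under this averaged law.

Any weak limit of averaged laws as $n\to\infty$ is translation invariant. It is also stationary for the coupled gas, since by Dynkin's formula the generator applied to a local function has mean $O(1/n)$. By (A2) it is concentrated on ordered pairs. For such pairs \eqref{eq:hprop} gives
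\[
V_\ell\le|\hat\jmath(\eta)-f(\hat\eta)|+|\hat\jmath(\xi)-f(\hat\xi)| .
\]
Applying (A1) to both marginals, we obtain
\[
\limsup_{n\to\infty}\delta(\ell,n)\le2\sup_\rho\nu_\rho\bigl(|\hat\jmath-f(\hat\eta)|\bigr).
\]
The function of $\rho$ on the right tends to zero as $\ell\to\infty$ by the ergodic theorem. The ordered coupling shows that it is Lipschitz uniformly in $\ell$, so the convergence is uniform.

We can therefore let $\ell_N\to\infty$ so slowly that $\delta(\ell_N,\lfloor\sqrt N\rfloor)\to0$ for each of the finitely many gases and their reflections. The lemma follows by covering $NO'$ with disjoint boxes of side $\lfloor\sqrt N\rfloor$.
\end{proof}

\begin{proposition}[Compactness]\label{prop:comp}
Let $\eta^N$ be admissible in $O$. Every subsequence has a further subsequence along which, almost surely, $U^N=\av{\eta^N}$ is precompact in $L^1_\loc(O)$ and all its limit points are Kruzhkov solutions.
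\end{proposition}
\begin{proof}
Couple $\eta^N$ to a gas $\xi^N$ on $\Z$ with law $\nu_\kappa$. Then $\av{\xi^N}\to\kappa$ in mean square. Let $H^N$ be the piecewise linear function of $x$ that agrees with $\av{\tilde h}$ at the points $i/N$. Averaging \eqref{eq:micro2} over blocks gives, on compact subsets of $O$ and for large $N$,
\[
\partial_t\av{\tilde e}+\partial_xH^N\le0 .
\]
By \eqref{eq:cov}, $\E\av Y^2\le C/\ell_N$. Hence $\av{\tilde e}-\av e$ and $H^N-\av h$ tend to zero in mean square. The integrand in Lemma~\ref{lem:block} is bounded, so it too tends to zero in mean square. Thus
\begin{equation}\label{eq:approx}
\partial_t(U^N-\kappa)^++\partial_xq_+(U^N,\kappa)\le\partial_tr_1^N+\partial_xr_2^N,
\end{equation}
where $\E\iint_{O'}|r^N|^2\to0$ for all compact $O'$. The same holds for $(\kappa-U^N)^+$ and $q_+(\kappa,U^N)$.

Pass to a subsequence along which, almost surely, the remainders tend to zero in $L^2_\loc$ for all rational $\kappa$, and fix such a sample. Every strong limit point of $U^N$ is then a Kruzhkov solution. The difference of the two sides of \eqref{eq:approx} has a sign and is bounded as a distribution, so it is a locally bounded sequence of measures. The left side is also bounded in $W^{-1,\infty}$. By Murat's lemma it is precompact in $H^{-1}_\loc$; see \cite{Tar,Daf} for this and for the div--curl lemma.

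It remains to carry out Tartar's reduction, which we include because $f$ is only Lipschitz. Let $\sigma$ be the Young measure of a subsequence at a typical point. Put
\[
\bar\rho=\int\rho\,d\sigma,\quad \bar f=\int f\,d\sigma,\quad
\alpha(\kappa)=\int(\rho-\kappa)^+d\sigma,\quad\beta(\kappa)=\int q_+(\rho,\kappa)\,d\sigma .
\]
The div--curl lemma for the entropy pairs with parameters $0$ and $\kappa$ gives
\[
\int(\rho-\bar\rho)\,q_+(\rho,\kappa)-(f(\rho)-\bar f)(\rho-\kappa)^+\,d\sigma=0,
\]
first for rational $\kappa$ and then for all $\kappa$. This simplifies to $(\kappa-\bar\rho)\beta=(f(\kappa)-\bar f)\alpha$.

Suppose that $\sigma$ is not a point mass, and let $\kappa$ range over the interior of the convex hull of its support. There $s=\beta/\alpha$ is locally Lipschitz and $f=\bar f+(\kappa-\bar\rho)s$. With $P(\kappa)=\sigma(\rho>\kappa)$ we have $\alpha'=-P$ and $\beta'=-f'P$ a.e. Differentiating $\beta=s\alpha$ therefore gives
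\[
0=s'\bigl(\alpha+(\kappa-\bar\rho)P\bigr)=s'\int_{\{\rho>\kappa\}}(\rho-\bar\rho)\,d\sigma .
\]
The last integral is positive. So $s$ is constant and $f$ is affine on an interval, contrary to (A3). Hence $\sigma$ is a point mass, and the subsequence converges strongly.
\end{proof}

\section{Stationary measures at a vertex}\label{sec:stat}

In this section we work on the star of a fixed vertex $v$. We use some standard facts about Feller processes on compact spaces \cite[Section I.1]{Lig}. Limit points of time averaged laws are stationary. The stationary measures form a compact convex set, so each is a mixture of extremal ones by Choquet's theorem. A process started from an extremal stationary measure is ergodic in time.

\begin{theorem}[Far field]\label{thm:far}
Let $\mu$ be an extremal stationary measure of the star, and let $\xi^N$ be processes with this law. There is a vector $c(\mu)\in B_v$ such that, on each branch $k$,
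\[
\av{\xi^N}\to c^k(\mu)\qquad\text{in $L^1_\loc$, in probability.}
\]
In particular, $n^{-1}\sum_{i=1}^n\xi^k_i\to c^k(\mu)$ in $L^1(\mu)$.
\end{theorem}
\begin{proof}
Fix a branch. By stationarity we may start $\xi^N$ at time $-N^2$. Put $W^N=\av{\xi^N}$ on $(0,\infty)\times\R$.

\emph{Step 1: there is no entropy dissipation in the far field.} We claim that for each $\kappa$ there is a number $Q(\kappa)$ such that, for all $\varphi\in C_c^\infty([0,\infty)\times\R)$,
\begin{equation}\label{eq:nodiss}
\iint(W^N-\kappa)^+\varphi_t+q_+(W^N,\kappa)\varphi_x\,dx\,dt+Q(\kappa)\int\varphi(0,t)\,dt\to0
\end{equation}
in probability. This statement depends only on the law of $\xi^N$, so we are free to choose a different coupling for each $\kappa$.

Couple the star to a gas $\zeta$ on $\Z$ along the chosen branch. Time averaging $\mu\otimes\nu_\kappa$ gives a stationary measure for the pair with marginals $\mu$ and $\nu_\kappa$. Decompose it into extremal stationary measures. Since $\mu$ is extremal, almost every component has first marginal $\mu$. Also, almost every component gives full mass to the event $n^{-1}\sum_{i=1}^n\zeta_i\to\kappa$. Choose a component $\bar\mu$ with both properties, and let $(\xi^N,\zeta^N)$ have law $\bar\mu$. By stationarity, $\iint(\av{\zeta^N}-\kappa)\varphi\to0$ in mean for every test function. Proposition~\ref{prop:comp} improves this to $\av{\zeta^N}\to\kappa$ in $L^1_\loc$, in probability.

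Let $e$, $h$ and $\Gamma$ refer to the pair $(\xi^N,\zeta^N)$, and put $Q_i=\bar\mu(h_i)$. By \eqref{eq:micro} and stationarity, the nonnegative measure $d\Gamma_i$ has mean $(Q_{i-1}-Q_i)\,dt$ for $i\ge i_0$. So the bounded sequence $Q_i$ decreases to a limit, which we call $Q(\kappa)$.

Fix $z\ge i_0$ and write $\varphi_i(t)=\varphi(i/N,t/N)$. Summing \eqref{eq:micro2} by parts, we get
\[
\frac1N\sum_{i>z}\int\varphi_i\,d\Gamma_i
=\frac1N\sum_{i>z}\int\tilde e_i\varphi_i'+\tilde h_i(\varphi_{i+1}-\varphi_i)\,dt+\frac1N\int\tilde h_z\varphi_{z+1}\,dt .
\]
The left side has mean absolute value at most $C(Q_z-Q(\kappa))$. On the right, the terms containing $Y$ tend to zero in mean square by \eqref{eq:cov}. In the sum, replacing $e$ and $h$ by their block averages costs $O(\ell_N/N)$. By Lemma~\ref{lem:block}, the sum therefore differs from the double integral in \eqref{eq:nodiss} by a term that tends to zero in mean. Here a thin strip along $x=0$ is negligible, because the integrands are bounded. Since $\bar\mu$ is ergodic in time, the last term tends to $Q_z\int\varphi(0,t)\,dt$ in mean. Letting $N\to\infty$ and then $z\to\infty$ proves \eqref{eq:nodiss}.

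\emph{Step 2: the limit is a deterministic constant.} Given a subsequence, choose a further one along which, almost surely, Proposition~\ref{prop:comp} applies and \eqref{eq:nodiss} holds for all rational $\kappa$ and a countable dense set of $\varphi$. Fix such a sample, and let $w$ be a limit point of $W^N$. Then
\begin{equation}\label{eq:w}
\iint(w-\kappa)^+\varphi_t+q_+(w,\kappa)\varphi_x\,dx\,dt+Q(\kappa)\int\varphi(0,t)\,dt=0
\end{equation}
for all rational $\kappa$ and all $\varphi$. Concentrating $\varphi$ at $x=0$ shows that the trace satisfies $q_+(w(0,t),\kappa)=Q(\kappa)$ for a.e.\ $t$. Thus there is a number $c$ with $Q(\kappa)=q_+(c,\kappa)$ for all rational $\kappa$. By Lemma~\ref{lem:trace} it is unique, so it depends neither on the sample nor on the subsequence.

With $q_+(c,\kappa)$ in place of $Q(\kappa)$, the identity \eqref{eq:w} extends to all $\kappa$. It also holds with $w$ replaced by the constant $c$. We subtract the two identities and differentiate in $\kappa$, using
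\[
(w-\kappa)^+=\int_\kappa^K\ind_{\{w>s\}}\,ds,\qquad q_+(w,\kappa)=\int_\kappa^Kf'(s)\ind_{\{w>s\}}\,ds .
\]
For a.e.\ $s$, the function $g=\ind_{\{w>s\}}-\ind_{\{c>s\}}$, extended by zero to $x<0$, then solves $g_t+f'(s)g_x=0$ on $\R^2$. If $f'(s)\ne0$, every characteristic meets $\{x<0\}$, so $g=0$. Such $s$ are dense by (A3). Hence $w=c$ a.e., which proves the first assertion. The second follows because the law of $W^N(\cdot,t)$ does not depend on $t$.
\end{proof}

\begin{definition}[Germ of a junction]\label{def:germ}
We put
\[
\stat_v=\{c(\mu):\ \mu\text{ is an extremal stationary measure of the star of }v\},\qquad\germ_v=\stat_v^* .
\]
\end{definition}

The elements of $\stat_v$ play the role of the discrete stationary solutions of \cite{FMR}.

\begin{proposition}\label{prop:rich}
The set $\stat_v$ is rich. Consequently $\germ_v$ is mutually consistent.
\end{proposition}
\begin{proof}
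Let $r\in B_v$. Start the star $\xi$ with independent samples of $\nu^k_{r^k}$ on the branches and with empty vertex sites. Choose $T_n\to\infty$ such that the laws averaged over $[0,T_n]$ converge to a stationary measure $\mu$. Write $\mu=\int\mu'\,\mathsf m(d\mu')$ with $\mu'$ extremal. The map $\mu'\mapsto c(\mu')$ is measurable, as a pointwise limit of continuous maps. Let $\pi$ be the image of $\mathsf m$ under it.

Fix a branch $k$ and $\kappa\ge r^k$. By (A1) we can couple $\xi$ along this branch to a gas $\zeta$ with law $\nu_\kappa$, in such a way that $e_i=(\xi^k_i-\zeta_i)^+$ vanishes at time zero for all $i\ge1$. For $i_0\le i<i'$, \eqref{eq:micro} gives
\begin{equation}\label{eq:outflow}
0\le\E\sum_{i<y\le i'}e_y(t)\le\int_0^t\E(h_i-h_{i'})\,ds .
\end{equation}
Since $e$ is integer valued, \eqref{eq:hprop} implies $|h_y|\le C\sum_{|y'-y|\le R}e_{y'}$. So for $y\ge i_0$,
\[
\E e_y(t)\le C\int_0^t\max_{|y'-y|\le R+1}\E e_{y'}(s)\,ds .
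\]
Iterating, we find $\E e_y(t)\le K(Ct)^n/n!$ for $y\ge i_0+n(R+1)$. We may thus let $i'\to\infty$ in \eqref{eq:outflow} and conclude that $\int_0^t\E h_i\,ds\ge0$.

Along a subsequence of $(T_n)$, the time averaged laws of the pair converge to a stationary measure $\bar\mu$. Its marginals are $\mu$ and $\nu_\kappa$, and $\bar\mu(h_i)\ge0$ for all $i\ge i_0$. Start the pair from $\bar\mu$, and let $W^N$ be the block average of its first component on branch $k$. Lemma~\ref{lem:block}, followed by Theorem~\ref{thm:far} for each $\mu'$ and dominated convergence, gives
\[
0\le\E\iint_{[1,2]^2}\av h=\E\iint_{[1,2]^2}q^k_+(W^N,\kappa)+o(1)\longrightarrow\int q^k_+(c^k,\kappa)\,\pi(dc).
\]
This is the first half of \eqref{eq:rich}. For $\kappa\le r^k$ we start with $\zeta\le\xi$ on the branch and exchange the roles of the two processes. The measures $\mu$ and $\pi$ were chosen independently of $k$ and $\kappa$, so $\stat_v$ is rich. The last assertion is Lemma~\ref{lem:rich}.
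\end{proof}

\section{Convergence of the particle systems}\label{sec:conv}

Let $\eta^N$ be a particle system on a network whose gases satisfy (A1)--(A3). For an edge $k$ and $\varphi\in C_c(0,L^k)$, put
\[
X^{N,k}_\varphi(t)=\frac1N\sum_i\varphi(i/N)\,\eta_i^{N,k}(Nt).
\]

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
Let $\bar u^k\colon(0,L^k)\to[0,K^k]$ be measurable, and assume that $X^{N,k}_\varphi(0)\to\int\varphi\bar u^k\,dx$ in probability for all $k$ and $\varphi$. Then \eqref{eq:net} has a unique entropy solution $u$ with respect to the germs of Definition~\ref{def:germ}, and for all $k$, $\varphi$ and $T$,
\[
\sup_{0\le t\le T}\Bigl|X^{N,k}_\varphi(t)-\int\varphi(x)u^k(x,t)\,dx\Bigr|\to0\qquad\text{in probability.}
\]
Moreover, the block averages $U^{N,k}=\av{\eta^{N,k}}$ converge to $u^k$ in $L^1_\loc$, in probability.
\end{theorem}

Every measurable $\bar u$ is the profile of a sequence of product measures, so entropy solutions exist for all initial data.

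\begin{proof}
Uniqueness follows from Theorem~\ref{thm:uni} and Proposition~\ref{prop:rich}.

\emph{Step 1: the vertices.} Fix $v$ and $c=c(\mu)\in\stat_v$, and choose $a>0$ with $2a<\min_kL^k$. Let $\xi^N$ be the star of $v$ with law $\mu$, coupled to $\eta^N$ through all moves that meet the sites within distance $aN$ of $v$. Let $0\le\theta\in C_c^\infty([0,a))$ equal one near $0$, and let $0\le\psi\in C_c^\infty(0,\infty)$.

Apply \eqref{eq:weighted} with the weights $\theta(i/N)$ on the branches and $1$ on the vertex sites. Multiply by $\psi(t/N)/N$ and integrate in time. The martingale term has variance $O(N^{-2})$, and the vertex sites contribute $O(1/N)$. Passing to block averages, we get
\[
\sum_{k\in\Ind_v}\iint\av{e^k}\,\theta\psi'+\av{h^k}\,\theta'\psi\,dx\,dt\ge-o(1),
\]
where $o(1)$ tends to zero in probability. Add the same inequality with $\eta^N$ and $\xi^N$ exchanged. By Lemma~\ref{lem:block} and Theorem~\ref{thm:far},
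\begin{equation}\label{eq:adapted}
\sum_{k\in\Ind_v}\iint|U^{N,k}-c^k|\,\theta\psi'+q^k(U^{N,k},c^k)\,\theta'\psi\,dx\,dt\ge-o(1).
\end{equation}

\emph{Step 2: continuity in time.} Inside an edge we have $d\eta_i=dA_{i-1}-dA_i$, where $A$ now refers to the pair $(\eta^N,0)$. For smooth $\varphi$, summation by parts and Doob's inequality give
\begin{equation}\label{eq:time}
|X^{N,k}_\varphi(t)-X^{N,k}_\varphi(s)|\le C|t-s|+o(1),
\end{equation}
where $o(1)$ tends to zero in probability, uniformly in $s,t\in[0,T]$.

\emph{Step 3: identification of the limit.} Given a subsequence, choose a further one along which the following hold almost surely. Proposition~\ref{prop:comp} applies on every edge. The initial data converge, and the errors in \eqref{eq:adapted} and \eqref{eq:time} tend to zero, for all integers $T$ and for countable dense sets of $c$, $\theta$, $\psi$ and $\varphi$.

Fix such a sample and a limit point $\tilde u$ of $U^N$. It is a Kruzhkov solution on each edge. By \eqref{eq:time} it attains $\bar u$ weakly, so its strong initial trace is $\bar u$. It satisfies \eqref{eq:adapted} without the error term, for all $c\in\stat_v$, $\theta$ and $\psi$. Replacing $\theta(x)$ by $\theta(x/\varepsilon)$ and letting $\varepsilon\to0$ gives
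\[
\sum_{k\in\Ind_v}q^k(\tilde u^k(0,t),c^k)\le0\qquad\text{for a.e. }t .
\]
Since $\stat_v$ is separable, the traces lie in $\stat_v^*=\germ_v$ for a.e.\ $t$. Thus $\tilde u$ is an entropy solution. This proves existence, and by uniqueness $\tilde u$ depends neither on the sample nor on the subsequence. Hence $U^N\to u$ in probability. It follows that $X^{N,k}_\varphi$ converges in $L^1(0,T)$, and \eqref{eq:time} makes the convergence uniform. Continuous $\varphi$ are handled by approximation.
\end{proof}

\begin{corollary}\label{cor:max}
Suppose that $n^{-1}\sum_{i=1}^n\xi^k_i\to c^k$ in probability on each branch, under some stationary measure of the star of $v$. Then $c\in\germ_v$. The set $\germ_v$ is the only maximal mutually consistent set containing $\stat_v$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main} the constant $c$ is an entropy solution, so $c\in\germ_v$. In particular $\stat_v\subset\germ_v$. Every mutually consistent set containing $\stat_v$ lies in $\stat_v^*=\germ_v$.
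\end{proof}

The germ can also be described by a Riemann solver. Let $g^k$ be the Godunov flux: $g^k(a,b)=\min_{[a,b]}f^k$ if $a\le b$, and $g^k(a,b)=\max_{[b,a]}f^k$ if $a\ge b$.

\begin{proposition}[Riemann solver]\label{prop:riem}
For every $r\in B_v$ there is $c\in\germ_v$ with
\begin{equation}\label{eq:god}
f^k(c^k)=g^k(c^k,r^k)\qquad\text{for all }k\in\Ind_v .
\end{equation}
The numbers $\Phi^k(r)=f^k(c^k)$ do not depend on the choice of $c$. They are the fluxes into the branches for the entropy solution on the star with constant initial data $r$. Moreover:
\begin{itemize}
\item[(i)] $\germ_v=\{r:\Phi^k(r)=f^k(r^k)\text{ for all }k\}$;
\item[(ii)] if $r\le\tilde r$ and $r^k=\tilde r^k$, then $\Phi^k(r)\le\Phi^k(\tilde r)$;
\item[(iii)] if the junction moves are conservative, then $\sum_k\Phi^k=0$.
\end{itemize}
\end{proposition}
\begin{proof}
By uniqueness, the solution $u$ with data $r$ is self-similar, so its trace is a constant $c\in\germ_v$. Extending $u^k$ by $c^k$ to $x<0$ gives the Kruzhkov solution of the Riemann problem $(c^k,r^k)$ on the line. This proves \eqref{eq:god}. It also shows that $u^k$ is monotone in $x$ and that
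\begin{equation}\label{eq:mass}
\int_0^\infty(u^k(x,t)-r^k)\,dx=t\bigl(f^k(c^k)-f^k(r^k)\bigr).
\end{equation}
Let $\tilde c\in\germ_v$ also satisfy \eqref{eq:god}. Since $g^k$ is nondecreasing in its first argument, $q^k(c^k,\tilde c^k)=|f^k(c^k)-f^k(\tilde c^k)|$. Mutual consistency forces all these terms to vanish.

If $r\in\germ_v$, we can take $c=r$. Conversely, if the right side of \eqref{eq:mass} vanishes for all $k$, then $u\equiv r$ by monotonicity, so $r\in\germ_v$. This is (i). Ordered configurations remain ordered, so $r\le\tilde r$ implies $u\le\tilde u$, and (ii) follows from \eqref{eq:mass}. In case (iii) the empty and the full configuration are stationary. By Corollary~\ref{cor:max}, $c$ is consistent with both $0$ and $(K^k)_k$, which means $\pm\sum_kf^k(c^k)\le0$.
\end{proof}

On a tree, the conservation law also determines the stationary currents.

\begin{corollary}[Stationary currents]
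Let the network be a tree with finite edges. Let $J_N$ be the mean current along the edge $k$ under any stationary measure at scale $N$. Let $\theta$ be a smooth nondecreasing function on this edge, equal to $0$ near its start and to $1$ near its end. Then for every entropy solution $u$, both of the following limits exist, and
\[
\lim_{N\to\infty}J_N=\lim_{T\to\infty}\frac1T\int_0^T\!\!\int\theta'f^k(u^k)\,dx\,dt .
\]
\end{corollary}
\begin{proof}
Extend $\theta$ by constants to the two components of the rest of the tree. Couple the stationary process $\xi^N$ to a process $\eta^N$ that converges to $u$. There are $O(N)$ sites, so \eqref{eq:weighted} with the weights $\theta$ and $1-\theta$ gives
\[
\Bigl|\E\int_0^{NT}\sum_i(\theta_{i+1}-\theta_i)\,h_i(\eta^N,\xi^N)\,dt\Bigr|\le CN,
\]
with $C$ independent of $T$. The same holds with the two processes exchanged. Subtract, use \eqref{eq:hprop}, and divide by $NT$. By Theorem~\ref{thm:main}, and Lemma~\ref{lem:block} for the pair $(\eta^N,0)$,
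\[
\limsup_{N\to\infty}\Bigl|J_N-\frac1T\int_0^T\!\!\int\theta'f^k(u^k)\,dx\,dt\Bigr|\le\frac CT .
\]
Now let $T\to\infty$.
\end{proof}

\section{Examples}\label{sec:ex}

We cannot expect a formula for $\germ_v$ in general, since none is known even for the maximal current through a slow bond. In several basic cases, however, Proposition~\ref{prop:riem} determines the germ completely.

We call a flux $F$ \emph{bell-shaped} if it increases strictly up to some $\rho_*$ and decreases strictly afterwards. Its \emph{demand} and \emph{supply} are $D(a)=F(\min(a,\rho_*))$ and $S(a)=F(\max(a,\rho_*))$, and its Godunov flux is $\min(D(a),S(b))$.

\subsection{Merging roads}
Consider Example~\ref{ex:merge}, with incoming branches $1,\dots,m$ and outgoing branch $0$. With $F(u)=u(1-u)$, the outward fluxes are $f^0=F$ and $f^k=-F$ for $k\ge1$. Let $J_0=\Phi^0$ and $J_k=-\Phi^k$ be the currents in the direction of travel.

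\begin{theorem}[TASEP merge]
For every $r\in[0,1]^{m+1}$,
\[
J_0(r)=\min\Bigl(\sum_{k=1}^mD(r^k),\,S(r^0)\Bigr),\qquad J_k(r)=\min\bigl(D(r^k),\tau\bigr),
\]
where $\tau\ge0$ is such that $J_1+\dots+J_m=J_0$.
\end{theorem}

For $m=2$ this is Daganzo's merge rule with equal priorities \cite{Dag}.

\begin{proof}
Condition \eqref{eq:god} reads
\begin{equation}\label{eq:merge}
J_k=F(c^k)=\min\bigl(D(r^k),S(c^k)\bigr),\qquad J_0=F(c^0)=\min\bigl(D(c^0),S(r^0)\bigr),
\end{equation}
and $J_0=\sum_{k\ge1}J_k$ by Proposition~\ref{prop:riem}(iii). Call an incoming branch \emph{congested} if $J_k<D(r^k)$. If no branch is congested, the claim follows from $J_0\le S(r^0)$.

Otherwise, let $r'$ be obtained from $r$ by setting $r^k=1$ on all congested branches. On these branches $F(c^k)=S(c^k)\le D(1)$. So the same $c$ satisfies \eqref{eq:merge} for $r'$, and $J(r')=J(r)$.

Let $k$ be congested, let $l\ne k$ be incoming, and obtain $r''$ from $r'$ by raising its $l$-th entry to $1$. By Proposition~\ref{prop:riem}(ii), this decreases no $\Phi^i$ with $i\ne l$. By (iii), it therefore does not increase $\Phi^l$. Since $r''$ is symmetric in $k$ and $l$,
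\[
J_l(r')\le J_l(r'')=J_k(r'')\le J_k(r').
\]
Thus every congested branch carries the current $\tau=\max_{l\ge1}J_l$. This gives $J_l=\min(D(r^l),\tau)$ for all $l\ge1$.

It remains to show that $J_0\ge S(r^0)$. Let $\hat r$ have entry $r^0$ on branch $0$, entry $1$ on the congested branch $k$, and entry $0$ elsewhere. Put $\rho=\max(r^0,1/2)$. The Bernoulli measure with density $\rho$ on the branches $k$ and $0$, with the other branches empty, is stationary, because it evolves as TASEP on $\Z$. Its vector of densities lies in $\germ_v$ by Corollary~\ref{cor:max}, and it satisfies \eqref{eq:merge} for $\hat r$. Hence, by (ii),
\[
J_0(r')\ge J_0(\hat r)=F(\rho)=S(r^0).\qedhere
\]
\end{proof}

For instance, two full roads feeding an empty one each carry the current $1/8$, and a jam of density $(2+\sqrt2)/4$ forms in front of the junction; compare \cite{ZKR}. Exchanging particles and holes gives the rule for one road splitting into $m$ roads, with rate one on every bond. The limit of TASEP with unit rates is therefore explicit on every network built from such merges and splits.

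\subsection{Open boundaries}
\begin{theorem}[Effective density]\label{thm:eff}
Let $v$ have degree one, with arbitrary junction moves, and suppose that $f$ or $-f$ is bell-shaped. Then there is $b\in[0,K]$ with $\Phi=g(b,\cdot)$. Hence $\germ_v=\{r:f(r)=g(b,r)\}$, which is the BLN boundary condition with datum $b$.
\end{theorem}
\begin{proof}
The holes form a system of the same kind, with flux $-f(K-\cdot)$. So we may assume that $f$ is bell-shaped. Let $b\in\germ_v$ satisfy \eqref{eq:god} for $r=0$. Then $f(b)=D(b)$, so $b\le\rho_*$.

Let $r$ be arbitrary. If $f(b)\le S(r)$, then $b$ satisfies \eqref{eq:god} for $r$, and $\Phi(r)=f(b)$. If $S(r)<f(b)$, let $c\in\germ_v$ satisfy \eqref{eq:god}. Then $f(c)\le S(r)<f(b)$. As $q(c,b)\le0$, we must have $c>b$, and therefore $c>\rho_*$. So $D(c)=\max f$ and $\Phi(r)=S(r)$. In both cases $\Phi(r)=\min(D(b),S(r))$.
\end{proof}

This covers all exclusion processes of Example~\ref{ex:gas}, with particles created and removed at arbitrary constant rates on finitely many sites.

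\begin{remark}
Theorem~\ref{thm:eff} fails for any gas with $f(a)>0>f(a')$ for some $a<a'$. A closed end has $\Phi\equiv0$ by Proposition~\ref{prop:riem}(iii). But $g(b,0)=g(b,K)=0$ would require $f\le0$ on $[0,b]$ and $f\ge0$ on $[b,K]$.
\end{remark}

Finally, consider the nearest neighbour exclusion process on $\{1,\dots,N\}$. Particles jump to the right at rate $p_+$ and to the left at rate $p_-$, with $p=p_+-p_->0$. They enter and leave at site $1$ at rates $\alpha$ and $\gamma$, and at site $N$ at rates $\delta$ and $\beta$. Let
\[
\varrho(\alpha,\gamma)=\frac{p+\alpha+\gamma-\sqrt{(p-\alpha+\gamma)^2+4\alpha\gamma}}{2p},
\]
which is the smaller root of
\begin{equation}\label{eq:root}
\alpha(1-\rho)-\gamma\rho=p\rho(1-\rho).
\end{equation}

\begin{corollary}[Open exclusion process]
For all $\alpha,\beta,\gamma,\delta\ge0$, the hydrodynamic limit is the entropy solution of $u_t+p(u(1-u))_x=0$ on $(0,1)$ with BLN data $\varrho(\alpha,\gamma)$ at $x=0$ and $1-\varrho(\beta,\delta)$ at $x=1$.
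\end{corollary}

These are the boundary values conjectured in \cite{Xu22}, where the rates may also depend on time and the stirring may be accelerated. The result of \cite{Bah12} covers rates that satisfy one linear relation at each end.

\begin{proof}
By reflection and particle--hole symmetry it suffices to treat the left end. Let $\mathcal L$ be the generator on the half-line. For $0<\rho<1$ and a local function $G$, the usual change of variables gives
\[
\nu_\rho(\mathcal LG)=\Bigl(\frac{\alpha(1-\rho)-\gamma\rho}{\rho(1-\rho)}-p\Bigr)\,\nu_\rho\bigl((\eta_1-\rho)G\bigr).
\]
So $\nu_\rho$ is stationary whenever $\rho\in[0,1)$ solves \eqref{eq:root}, the case $\rho=0$ being trivial.

Let $b\le1/2$ be as in the proof of Theorem~\ref{thm:eff}, and note that $\germ_v\cap[0,1/2]=\{b\}$. If $\varrho(\alpha,\gamma)\le1/2$, then $b=\varrho(\alpha,\gamma)$ by Corollary~\ref{cor:max}.

If $\varrho(\alpha,\gamma)>1/2$, then $\alpha>\alpha':=\gamma+p/2$. For the entry rate $\alpha'$, the value $1/2$ solves \eqref{eq:root}, so the effective density is $1/2$. Started from the empty configuration, the process with rate $\alpha$ dominates the one with rate $\alpha'$. By \eqref{eq:mass} we get $f(b)\ge f(1/2)$, so $b=1/2$. In both cases $g(b,\cdot)=g(\varrho(\alpha,\gamma),\cdot)$.
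\end{proof}

\section{Summary and Outlook}

We have shown that contractive particle systems on a network have a deterministic Euler limit. The condition at each vertex depends only on the star of that vertex, and it is generated by the far fields of the extremal stationary measures of the star. The proof uses no formula for these measures. For merging TASEPs and for the open exclusion process we have computed the condition explicitly.

Two hypotheses are essential to our argument. The nonlinearity (A3) provides compactness and rigidity of the far field, and it excludes edges without drift. The contraction property \eqref{eq:move} excludes, for example, first-in-first-out splits at which each car has a fixed destination. Limits for such junctions, rates of convergence, and stationary currents on networks with cycles are left open.

\end{document}
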